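\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Twist}{\mathsf{Twist}}
\newcommand{\Shape}{\mathsf{Shape}}
\newcommand{\CheatShape}{\mathsf{Cheat\text{-}Shape}}
\newcommand{\E}{\mathop{\mathbb E}\nolimits}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{\emph{#1}}.}

\title{A simple total function with an exponential\\ quantum advantage in communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We give a short, self-contained proof of Gavinsky's exponential separation between quantum and randomised communication for total functions.
Our function is a disjunction of equalities on $N$-bit inputs; it has a two-message quantum protocol of cost in $O(\log^2N)$, and its interactive randomised complexity is in $\Omega(\sqrt N)$.
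\end{abstract}

\section{Introduction}

Alice holds $x$, Bob holds $y$, and they want to evaluate $F(x,y)$ while communicating as little as possible.
How much can they save by sending qubits instead of bits?
The question has two versions.

\begin{itemize}
\item A \emph{partial} function comes with a promise on $(x,y)$, and a protocol may behave arbitrarily when the promise fails.
This suits quantum protocols, which typically estimate some quantity and need it to stay away from a threshold.
\item A \emph{total} function has to be computed correctly on all pairs.
\end{itemize}

Exponential savings were found much earlier in the first version than in the second.
The results closest to ours are these.

\begin{itemize}
\item In 1999 Raz \cite{Raz} separated bounded-error quantum and randomised communication exponentially by a partial function.
In 2010 Klartag and Regev \cite{KR} did so with a single quantum message.
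\item In 2016 Gavinsky \cite{G16} gave another such partial function, $\Shape$, which asks whether two XOR-shared strings are close up to a cyclic shift.
\item In August 2026 Gavinsky \cite{G26} obtained the first exponential separation by a total function.
On $N$-bit inputs, his $\CheatShape$ has a protocol of cost in $O(\log^3N)$, consisting of a quantum message and a classical reply, while its randomised complexity is in $\Omega(N^{1/6}/\log^{4/3}N)$.
\item In September 2026 Le~Gall \cite{LG} developed this into a general conversion of partial functions into total ones.
He reached $\widetilde\Omega(\sqrt N)$ against two quantum messages of poly-logarithmic length, and $\Omega(N^{1-\varepsilon})$ against more messages.
\end{itemize}

Both \cite{G26} and \cite{LG} take the hardness of a partial function from earlier work.
They remove its promise by means of cheat sheets \cite{ABB} that hold fully linear PCPs \cite{BBC}, and then prove that the hardness survives.

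\subsection{Our result}

We define an explicit total function $\Twist_n$ on $N=5n$ bits per player.
It can be computed with a quantum message of $O(\log^2N)$ qubits followed by a classical reply of $O(\log N)$ bits, and its randomised complexity is in $\Omega(\sqrt N)$ (Theorem~\ref{thm:main}).
This is the separation of \cite{G26}, with the same message pattern and with both bounds improved.

The function asks whether one of $n$ \emph{exact} equalities holds.
There is no promise to remove, so cheat sheets and PCPs are not needed.
We import no communication lower bound either: beyond elementary probability and entropy, the proof uses only the inequalities of Pinsker and Doob.
The last section, which the separation does not need, applies the same method to $\CheatShape$ itself and proves the lower bound of \cite{G26} with a logarithmic factor to spare.

Several ideas are borrowed.
Hiding a shift between XOR-shared strings, and testing all shifts on the same phase states, comes from \cite{G16}; measuring along a matching goes back to \cite{BJK}.
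From \cite{G26} we take the plan of finding a candidate quantumly and checking it classically, and the use of inequality~\eqref{eq:overlap} in a rectangle bound.
Disjunctions of affine conditions on $x\oplus y$ were analysed through entropy loss by Chattopadhyay, Mande and Sherif \cite{CMS} and by Chattopadhyay, Garg and Sherif \cite{CGS}; Lemma~\ref{lem:matchings} is, for one particular family, a statement of the kind conjectured in \cite{CGS}.
Lemma~\ref{lem:biases} is a conditional relative of the level-two inequality of Fourier analysis \cite{OD}, and the stopping argument that follows it is a standard martingale device.
To our knowledge, the function and Lemmas~\ref{lem:two}, \ref{lem:biases} and~\ref{lem:matchings} are new.

\section{Models and conventions}

We write $R_\varepsilon(F)$ for the least worst-case cost of an interactive public-coin protocol that errs with probability at most $\varepsilon$ on each input.
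In an $A\rightsquigarrow B\to A$ protocol, a quantum message from Alice is followed by a classical one from Bob, and the answer is given by Alice; the players share neither randomness nor entanglement.
A \emph{rectangle} is the product of a set of Alice's inputs and a set of Bob's inputs.

Let $[m]=\{1,\dots,m\}$.
For a string $z$, its Hamming weight is $|z|$, and $z_{<j}=(z_1,\dots,z_{j-1})$.
Entropies are measured in nats.
Let $X$ be a random element of a finite set $S$.
Its \emph{deficit} is $\ln|S|-H(X)$, its \emph{density} is the function $f(v)=|S|\Pr[X=v]$, and $\Delta(X)$ is its total variation distance from the uniform distribution.
A subscript on $\E$ indicates a uniform average, so $\E_v\min\{f(v),1\}=1-\Delta(X)$.
Any two non-negative functions on $S$ satisfy
\begin{equation}\label{eq:overlap}
\E_v f(v)g(v)\ \ge\ \E_v\min\{f(v),1\}+\E_v\min\{g(v),1\}-1,
\end{equation}
because $ab\ge a+b-1$ for $a,b\in[0,1]$.

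We use two textbook inequalities.
\begin{itemize}
\item \emph{Pinsker} \cite{CT}: distributions at total variation distance $\delta$ have relative entropy at least $2\delta^2$.
In particular, the deficit of $X$ is at least $2\Delta(X)^2$.
\item \emph{Doob} \cite{Wil}: a martingale $\xi_1,\dots,\xi_r$ satisfies $\E\max_h\xi_h^2\le4\E\xi_r^2$.
\end{itemize}
For a random sign $Z\in\{-1,1\}$ with mean $a$, Pinsker's inequality and $\ln(1\pm a)\le\pm a$ give
\begin{equation}\label{eq:sign}
a^2/2\ \le\ \ln2-H(Z)\ \le\ a^2.
\end{equation}

\section{The function Twist}

Let $n=2^s-1$ with $s\ge2$.
Fix a generator $\omega$ of the multiplicative group of $\mathbb F_{2^s}$, and let $\Tr\colon\mathbb F_{2^s}\to\mathbb F_2$ be the trace (any non-zero linear map would do).
Split a string $z$ of $N=5n$ bits into a \emph{pattern} $p\in\{0,1\}^{2n}$ followed by a \emph{text} $t\in\{0,1\}^{3n}$.
For each \emph{shift} $i\in[n]$, put
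\[
M_i(z)=\bigl(p_j\oplus t_{j+i}\bigr)_{j\in[2n]},
\qquad
w_i=\bigl(\Tr(\omega^{j+2i})\bigr)_{j\in[2n]}.
\]
For $x,y\in\{0,1\}^N$, define
\[
\Twist_n(x,y)=
\begin{cases}
1&\text{if }M_i(x\oplus y)=w_i\text{ for some }i\in[n],\\
0&\text{otherwise.}
\end{cases}
\]
In words, the pattern must occur in the text after being twisted by a fixed mask that depends on the place of occurrence.
The masks serve a single purpose: they prevent many shifts from nearly matching at once.
Let $d_i(z)=|M_i(z)\oplus w_i|$, and call the shift $i$ \emph{close} if $d_i(z)\le n/12$.

\begin{lemma}\label{lem:two}
For every $z$, at most two shifts are close.
\end{lemma}

\begin{proof}
Let $G$ be a set of three shifts, and let $\alpha,\beta,\gamma$ be the three distinct elements $\omega^i$, $i\in G$.
The $j$th bit of $M_i(z)\oplus w_i$ is
\[
r(i,j)=p_j\oplus t_{j+i}\oplus\Tr(\omega^{j+2i}).
\]
For $u\in[n]$, add up $r(i,u+h)$ over the six ordered pairs $(i,h)$ of distinct elements of $G$.
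Each $p_{u+h}$ and each $t_{u+h+i}$ appears twice and cancels, which leaves
\[
\bigoplus_{i\ne h}r(i,u+h)
=\Tr\Bigl(\omega^u\sum_{i\ne h}\omega^{h+2i}\Bigr)
=\Tr\bigl(\omega^u(\alpha+\beta)(\beta+\gamma)(\gamma+\alpha)\bigr).
\]
As $u$ runs over $[n]$, the argument of the trace runs over all non-zero field elements.
So the sum equals $1$ for $(n+1)/2$ values of $u$, and each such sum contains a non-zero bit.
A given position $(i,j)$ is used for at most two values of $u$.
Hence $\sum_{i\in G}d_i(z)>n/4$, and one of the three shifts is not close.
\end{proof}

\subsection{Quantum protocol for Twist}

\begin{lemma}\label{lem:quantum}
For $0<\varepsilon<1/2$, there is an $A\rightsquigarrow B\to A$ protocol for $\Twist_n$ with error at most $\varepsilon$, in which Alice sends $O(\log n\cdot\log(n/\varepsilon))$ qubits and Bob sends $O(\log(n/\varepsilon))$ bits.
\end{lemma}

\begin{proof}
Put $z=x\oplus y$ and $q=\lceil60\ln(2n/\varepsilon)\rceil$.
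Alice sends $2q$ copies of the state
\[
\phi_x=\frac1{\sqrt N}\sum_{h\in[N]}(-1)^{x_h}\ket h.
\]
Bob applies $\ket h\mapsto(-1)^{y_h}\ket h$ to each of them, and so holds two copies of $\psi=\phi_z^{\otimes q}$.

\step{Testing one shift}
Let $\Pi_i$ project onto the orthogonal complement of the orthonormal vectors
\[
\frac{\ket j-(-1)^{w_{i,j}}\ket{2n+j+i}}{\sqrt2},\qquad j\in[2n].
\]
The squared inner product of the $j$th vector with $\phi_z$ is $0$ if $p_j\oplus t_{j+i}=w_{i,j}$, and $2/N$ otherwise.
Thus $\|\Pi_i\phi_z\|^2=1-2d_i(z)/N$, and the projector $\Lambda_i=\Pi_i^{\otimes q}$ satisfies
\begin{equation}\label{eq:test}
\begin{aligned}
d_i(z)=0&\quad\Longrightarrow\quad\Lambda_i\psi=\psi,\\
i\text{ is not close}&\quad\Longrightarrow\quad\|\Lambda_i\psi\|\le(29/30)^{q/2}\le\varepsilon/(2n).
\end{aligned}
\end{equation}

\step{Finding two candidates}
Bob measures his first copy of $\psi$ with $\{\Lambda_i,I-\Lambda_i\}$ for $i=1,2,\dots,n$ in turn.
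His first candidate is the first shift with outcome $\Lambda_i$, or $1$ if there is none.
He gets a second candidate from the second copy in the same way, scanning in the opposite direction.

Suppose that $d_i(z)=0$.
By Lemma~\ref{lem:two} there is at most one other close shift, so in one of the two scans none of the shifts $i_1,\dots,i_r$ that precede $i$ is close.
That scan returns $i$ with probability
\[
\|\Lambda_i(I-\Lambda_{i_r})\cdots(I-\Lambda_{i_1})\psi\|^2.
\]
There are at most $n$ factors.
Each has norm at most $1$ and, by \eqref{eq:test}, moves $\psi$ by at most $\varepsilon/(2n)$.
By telescoping, their product moves $\psi$ by at most $\varepsilon/2$, so the probability is at least $(1-\varepsilon/2)^2\ge1-\varepsilon$.

\step{Checking the candidates}
The condition $d_i(z)=0$ says that Alice's string $M_i(x)$ equals Bob's string $M_i(y)\oplus w_i$, so the usual equality test applies.
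Read these strings as polynomials of degree less than $2n$ over a field of characteristic two whose size is between $4n/\varepsilon$ and $8n/\varepsilon$.
Bob sends his two candidates, a fresh random field element, and the values of his two polynomials at that element.
Alice answers $1$ if, for at least one candidate, her polynomial takes the same value.

On a $1$-input, a correct shift is among the candidates with probability at least $1-\varepsilon$, and then Alice answers $1$.
On a $0$-input, whatever the candidates are, each passes with probability at most $\varepsilon/2$.
\end{proof}

\section{Overview of the lower-bound argument}

A cheap classical protocol has a large rectangle on which it answers $0$.
We show that if $X$ is uniform on either side of a large rectangle, then $M_i(X)$ is nearly uniform for most shifts $i$.
For those shifts the equality $M_i(x)\oplus M_i(y)=w_i$ is almost as likely inside the rectangle as in the whole space, so the protocol errs.

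To see why $\sqrt n$ is the right threshold, let $X$ be uniform on a linear subspace of codimension $D$.
If $M_i(X)$ is not uniform, then some non-empty parity of its bits is a parity check of the subspace.
Since shifts do not wrap around, the last pattern position $j$ and the last text position $l$ of this check satisfy $l-j=i$.
By Gaussian elimination there are at most $D$ possibilities for $j$ and at most $D$ for $l$.
So at most $D^2$ shifts are affected.

The next section carries out this count for an arbitrary distribution.
The role of a check ending at $(j,l)$ is played by the bias of $p_j\oplus t_l$ given the earlier bits of both strings.

\section{XORs along increasing matchings}

In this section bits are written as signs, so that XOR becomes multiplication.
Let $X=(P,T)$ be a random element of $\{-1,1\}^{n_1}\times\{-1,1\}^{n_2}$.
For $j\in[n_1]$ and $l\in[n_2]$, put
\[
F_{jl}=(P_{<j},T_{<l}),
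\qquad
\rho_{jl}=\E[P_jT_l\mid F_{jl}].
\]
Thus $\rho$ is a random matrix; we write $\|\rho\|=(\sum_{j,l}\rho_{jl}^2)^{1/2}$.

\begin{lemma}\label{lem:biases}
If $X$ has deficit at most $D$, where $D\ge1$, then $\E\|\rho\|\le10D$.
\end{lemma}

\begin{proof}
Write $\rho_{jl}=a_{jl}b_{jl}+c_{jl}$, where
\[
a_{jl}=\E[P_j\mid F_{jl}],\qquad b_{jl}=\E[T_l\mid F_{jl}],
\]
and $c_{jl}$ is the conditional covariance of $P_j$ and $T_l$.

\step{The covariances}
The covariance of two signs is, in absolute value, at most twice the total variation distance between their joint distribution and the product of its marginals.
So Pinsker's inequality gives $\E c_{jl}^2\le2I(P_j:T_l\mid F_{jl})$.
By the chain rule, applied in both indices,
\[
\E\|c\|^2\le2\sum_{j,l}I(P_j:T_l\mid P_{<j},T_{<l})
=2I(P:T)=2\bigl(H(P)+H(T)-H(X)\bigr)\le2D.
\]

\step{The products}
Put $A=\sum_j\max_la_{jl}^2$ and $B=\sum_l\max_jb_{jl}^2$, so that $\sum_{j,l}a_{jl}^2b_{jl}^2\le AB$.
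For fixed $j$, the sequence $a_{j1},\dots,a_{jn_2}$, followed by $\E[P_j\mid P_{<j},T]$, is a martingale.
Doob's inequality and \eqref{eq:sign} give
\[
\E\max_la_{jl}^2\le4\E\bigl(\E[P_j\mid P_{<j},T]^2\bigr)\le8\bigl(\ln2-H(P_j\mid P_{<j},T)\bigr).
\]
Summing over $j$, we get $\E A\le8(n_1\ln2-H(P\mid T))\le8D$.
Symmetrically, $\E B\le8D$.

By the triangle inequality, $\|\rho\|\le\|c\|+\sqrt{AB}\le\|c\|+(A+B)/2$.
Therefore $\E\|\rho\|\le\sqrt{2D}+8D\le10D$.
\end{proof}

An \emph{increasing matching} is a set $M=\{(j_1,l_1),\dots,(j_r,l_r)\}\subseteq[n_1]\times[n_2]$ with $j_1<\dots<j_r$ and $l_1<\dots<l_r$.
It defines the string $M(X)=(P_{j_h}T_{l_h})_{h\in[r]}$.
The maps $M_i$ in the definition of $\Twist_n$ arise in this way from the pairwise disjoint sets $\{(j,j+i):j\in[2n]\}$.

\begin{lemma}\label{lem:matchings}
Let $M_1,\dots,M_m$ be increasing matchings, no two of which share a pair, and suppose that $D=\sqrt m/4000\ge1$.
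If $X$ has deficit at most $D$, then
\[
\E_i\Delta(M_i(X))\le1/10.
\]
\end{lemma}

\begin{proof}
Put $S_i=(\sum_{(j,l)\in M_i}\rho_{jl}^2)^{1/2}$ and $\delta=1/20$.
Disjointness and the Cauchy--Schwarz inequality give $\E_iS_i\le\|\rho\|/\sqrt m$.
By Markov's inequality and Lemma~\ref{lem:biases},
\[
\E_i\Pr[S_i>\delta]\le\frac{10D}{\delta\sqrt m}=\frac1{20}.
\]
It remains to show, for each $i$, that
\begin{equation}\label{eq:stop}
\Delta(M_i(X))\le\delta+\Pr[S_i>\delta].
\end{equation}

Let $Z=M_i(X)=(Z_1,\dots,Z_r)$, and write $F_h$ and $\rho_h$ for $F_{jl}$ and $\rho_{jl}$ at the $h$th pair of $M_i$.
Then $\rho_h=\E[Z_h\mid F_h]$.
As the matching is increasing, $F_h$ determines both $Z_{<h}$ and $\rho_1,\dots,\rho_h$.
Take uniform signs $W_1,\dots,W_r$, independent of each other and of $X$, and set
\[
Z'_h=\begin{cases}
Z_h&\text{if }\rho_1^2+\dots+\rho_h^2\le\delta^2,\\
W_h&\text{otherwise.}
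\end{cases}
\]
The pair $(F_h,W_{<h})$ determines $Z'_{<h}$ and the case that applies at step $h$.
Given this pair, the mean $\rho'_h$ of $Z'_h$ is $\rho_h$ in the first case and $0$ in the second, so $\sum_h(\rho'_h)^2\le\delta^2$ always.
By the chain rule and \eqref{eq:sign},
\[
H(Z')\ge\sum_hH(Z'_h\mid F_h,W_{<h})\ge r\ln2-\E\sum_h(\rho'_h)^2\ge r\ln2-\delta^2.
\]
Pinsker's inequality now gives $\Delta(Z')\le\delta$.
Since $Z'=Z$ whenever $S_i\le\delta$, this proves \eqref{eq:stop}.
\end{proof}

\section{Randomised lower bound for Twist}

Let $\mu_0$ be the uniform distribution on pairs $(x,y)$.
Under $\mu_1$, a shift $i\in[n]$ is chosen uniformly, and $(x,y)$ is uniform subject to $M_i(x\oplus y)=w_i$.
As $M_i$ is linear and onto, this condition has $\mu_0$-probability $4^{-n}$.
So $\Twist_n$ equals $1$ always under $\mu_1$, and with probability at most $n4^{-n}$ under $\mu_0$.

\begin{lemma}\label{lem:rectangle}
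If $D=\sqrt n/4000\ge1$, then every rectangle $R$ satisfies
\[
\mu_0(R)\le\tfrac54\,\mu_1(R)+e^{-D}.
\]
\end{lemma}

\begin{proof}
We may assume that $\mu_0(R)\ge e^{-D}$.
Let $(X,Y)$ be uniform on $R$.
Then $X$ and $Y$ are independent, and each has deficit at most $D$.
Let $f_i$ and $g_i$ be the densities of $M_i(X)$ and $M_i(Y)\oplus w_i$.
By Bayes' rule, \eqref{eq:overlap} and Lemma~\ref{lem:matchings},
\begin{align*}
\frac{\mu_1(R)}{\mu_0(R)}
&=\E_i\,4^n\Pr[M_i(X)=M_i(Y)\oplus w_i]
=\E_i\E_vf_i(v)g_i(v)\\
&\ge1-\E_i\Delta(M_i(X))-\E_i\Delta(M_i(Y))\ge\frac45.\qedhere
\end{align*}
\end{proof}

\begin{theorem}\label{thm:main}
The total function $\Twist_n$, on $N=5n$ bits per player, has an $A\rightsquigarrow B\to A$ protocol with error at most $1/64$ and cost in $O(\log^2N)$, while
\[
R_{1/3}(\Twist_n)\in\Omega(\sqrt N).
\]
\end{theorem}

\begin{proof}
The protocol is given by Lemma~\ref{lem:quantum}.
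Now take a randomised protocol of cost $c$ and error at most $1/3$, and let the answer be announced at the end.
Once the coins are fixed, the inputs with answer $0$ split into at most $2^{c+1}$ rectangles.
Sum Lemma~\ref{lem:rectangle} over them and average over the coins.
The answer $0$ has probability at least $2/3-n4^{-n}$ under $\mu_0$ and at most $1/3$ under $\mu_1$, so for large $n$
\[
\frac23-n4^{-n}\le\frac54\cdot\frac13+2^{c+1}e^{-\sqrt n/4000}.
\]
Hence $c\in\Omega(\sqrt n)$.
\end{proof}

\section{Randomised lower bound for Cheat-Shape}

The separation is now proved.
We add a proof of the lower bound for the particular function of \cite{G26}.
The tables below are treated as in that paper.
Lemma~\ref{lem:matchings} replaces both the estimates imported there from \cite{G16} and the hybrid argument over the instances.

In this section $n$ is any large integer.
In an instance of $\Shape_n$, each player holds two $n$-bit strings; let $(p,t)$ be the XOR of the two inputs.
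The answer is $1$ if some cyclic shift of $p$ is within Hamming distance $2n/5$ of $t$, it is $0$ if all these distances lie in $[7n/15,8n/15]$, and otherwise it is undefined.

In $\CheatShape_n$, the players hold a tuple $(\mathbf x,\mathbf y)$ of $k=\lceil\log_2(2n+1)\rceil$ such instances.
They also hold tables $U$ and $V$, respectively, indexed by $\{0,1\}^k$ and with entries in a set $\Gamma=\{0,1\}^{1+\ell}$.
The value is $1$ exactly when all $k$ answers are defined and, for the string $L$ of these answers, $U_L\oplus V_L$ consists of the bit $1$ followed by a valid certificate for $(\mathbf x,\mathbf y)$.
The format of the certificates plays no role here: we allow any non-empty set of valid certificates for each tuple whose answers are defined.
With the format of \cite{G26}, the input length is $N_n\in O(n^3\log^2n)$.

\begin{theorem}
$R_{1/3}(\CheatShape_n)\in\Omega(\sqrt n)\subseteq\Omega\bigl(N_n^{1/6}/\log^{1/3}N_n\bigr)$.
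\end{theorem}

\begin{proof}
Put $m=\lfloor2n/5\rfloor$ and $D=\sqrt m/4000$.
Concatenate a player's $k$ first strings into a pattern and the $k$ second strings into a text.
For $J\in\{0,1\}^k$ and $i\in[m]$, let $M_{J,i}$ join bit $j$ of the first string to bit $j+i$ of the second, for all $j\in[n-m]$, in every instance $r$ with $J_r=1$.
For fixed $J$, these are $m$ disjoint increasing matchings.

\step{The distributions}
Let $\mu_0$ be uniform.
Under $\mu_0$ the value is $0$ with probability at least $1/2$, because of the first bit of $U_L\oplus V_L$.
Let $w(\mathbf x,\mathbf y)\in\Gamma$ be an accepted entry if all answers are defined, and arbitrary otherwise.
Under $\mu_1$, choose $J$ and $i$ uniformly, then $(\mathbf x,\mathbf y)$ uniformly subject to $M_{J,i}(\mathbf x)=M_{J,i}(\mathbf y)$, and then the tables uniformly subject to $U_J\oplus V_J=w(\mathbf x,\mathbf y)$.

An instance with $J_r=1$ has a shift at distance at most $m$, so its answer is $1$.
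The other instances are uniform.
By Hoeffding's inequality and the union bound, all of them have answer $0$ except with probability at most $2kne^{-n/450}$.
So, with $\mu_1$-probability $1-o(1)$, we have $L=J$ and the value is $1$.

\step{Large rectangles}
Suppose that $\mu_0(R)\ge e^{-D}$, and let $(\mathbf X,U;\mathbf Y,V)$ be uniform on the rectangle $R$.
Then $\mathbf X$ has deficit at most $D$, and subadditivity gives $\sum_J(\ln|\Gamma|-H(U_J\mid\mathbf X))\le D$.
Call $\mathbf x$ \emph{$J$-bad} if, given $\mathbf X=\mathbf x$, the entry $U_J$ is at distance more than $1/4$ from uniform.
By the inequalities of Pinsker and Markov,
\[
\E_J\Pr[\mathbf X\text{ is $J$-bad}]\le8D/2^k\in o(1).
\]
Let $f_J$ be the density of $\mathbf X$, reset to zero at the $J$-bad points, and define $g_J$ from Bob's side in the same way.
Apply \eqref{eq:overlap} to the conditional densities of $U_J$ and $V_J\oplus w(\mathbf x,\mathbf y)$.
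As in Lemma~\ref{lem:rectangle}, this gives
\[
\mu_1(R\mid J,i,\mathbf x,\mathbf y)\ge\tfrac12\,\mu_0(R)f_J(\mathbf x)g_J(\mathbf y).
\]

Fix $J$ and $i$.
Under $\mu_1$, the value $v=M_{J,i}(\mathbf x)$ is uniform, and given $v$ the strings $\mathbf x$ and $\mathbf y$ are independent and uniform on $M_{J,i}^{-1}(v)$.
So the mean of $f_J(\mathbf x)g_J(\mathbf y)$ is $\E_v\bar f(v)\bar g(v)$, where the bars denote averages over $M_{J,i}^{-1}(v)$.
The function $\bar f$ is the density of $M_{J,i}(\mathbf X)$ with the contribution of the bad points removed, so
\[
\E_v\min\{\bar f(v),1\}\ge1-\Delta(M_{J,i}(\mathbf X))-\Pr[\mathbf X\text{ is $J$-bad}],
\]
and likewise for $\bar g$.
Use \eqref{eq:overlap} once more, average over $J$ and $i$, and apply Lemma~\ref{lem:matchings}.
This yields $\mu_1(R)\ge\frac12(\frac45-o(1))\mu_0(R)$.
Hence, for large $n$, every rectangle satisfies $\mu_0(R)\le3\mu_1(R)+e^{-D}$.

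\step{Conclusion}
A constant number of repetitions reduces the error of a protocol from $1/3$ to $1/10$.
If $c$ is the resulting cost, then summing over rectangles as in Theorem~\ref{thm:main} gives
\[
\frac9{20}\le\frac3{10}+o(1)+2^{c+1}e^{-D},
\]
so $c\in\Omega(\sqrt n)$.
The bound in terms of $N_n$ follows from $n\le N_n\in O(n^3\log^2n)$.
\end{proof}

\end{document}
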